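\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,tikz}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\V}{\mathbf{V}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}

\title{Superelasticity and superconductivity have different exponents in planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider site percolation on the triangular lattice, each hexagon of the dual tiling being black with probability $p<1/2$. Let $\sigma(p)$ be the effective conductivity of the plane when the black hexagons are superconducting, and let $\mu(p)$ be its largest effective elastic modulus when they are perfectly rigid. We prove that for some $\epsilon>0$,
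\[\mu(p)\leq C\,(1/2-p)^{\epsilon}\,\sigma(p).\]
So the superelastic exponent $S$ is strictly smaller than the superconductivity exponent $s$, and the relation $S=s$ proposed in the physics literature fails. The gap comes from the rotations of the clusters, which release a fixed fraction of the elastic energy at each scale.
\end{abstract}
\maketitle

\section{Introduction}
De Gennes \cite{dG79} proposed that a sol approaching its gel point behaves like a random mixture of a normal conductor and a superconductor. This analogy led to the study of superelastic percolation \cite{Fen85,SG85}, where perfectly rigid clusters are embedded in an elastic matrix. As $p\uparrow p_c$, the elastic moduli are expected to diverge like $(p_c-p)^{-S}$, and the conductivity of the superconducting mixture like $(p_c-p)^{-s}$. A simple variational argument gives $S\leq s$, but whether equality holds in the plane has been disputed since the 1980s. Bergman found $S\approx s$ numerically \cite{Ber86}, and later gave a non-rigorous derivation of the exact relation $S=s$ \cite{Ber02}. The simulations in \cite{Fen85,AS90} gave smaller values of $S$, and Limat \cite{Lim88,Lim89} argued from a deterministic fractal that the coupling of displacements and rotations should produce a small correction. As far as we know, nothing beyond $S\le s$ has been proved. We show that the inequality is strict.

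The difference between the two problems is easy to describe. A superconducting cluster has one potential. A rigid cluster has a translation, whose two coordinates behave like potentials, and also an angle of rotation. If rotations are forbidden, the elastic problem is equivalent to two copies of the electrical one. So the question is whether allowing the clusters to turn saves only a bounded factor in the energy, or a power of $p_c-p$.

Let $\mathcal{T}$ be the triangular lattice, with set of sites $\V=\mathbb{Z}+e^{i\pi/3}\mathbb{Z}$. Each site $x$ is the center of a closed hexagon $H_x$ of the dual lattice. Under $P_p$, with expectation $E_p$, the sites and their hexagons are independently \textbf{black} with probability $p$ and \textbf{white} otherwise. Recall that $p_c=1/2$. A random field is \textbf{stationary} if it is a measurable function of the coloring that commutes with translations by $\V$. For such a field $f$ we put $\langle f\rangle=|H_0|^{-1}E_p\int_{H_0}f$. The \textbf{effective conductivity} is
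\[\sigma(p):=\inf\langle|\nabla\phi|^2\rangle,\]
where the infimum is over random $\phi\in H^1_{loc}(\mathbb{R}^2)$ such that $\nabla\phi$ is stationary, vanishes on the black hexagons, and has a given unit vector as its mean. By symmetry, the choice of this vector does not matter. The \textbf{effective stiffness} is
\[\mu(p):=\max_{\Xi}\,\inf\langle|\nabla^{sym}u|^2\rangle .\]
Here $\nabla^{sym}u$ is the symmetric part of $\nabla u$, and $\Xi$ ranges over symmetric matrices of norm one. The infimum is over random $u\in H^1_{loc}(\mathbb{R}^2;\mathbb{R}^2)$ such that $\nabla u$ is stationary and square integrable, $\langle\nabla u\rangle=\Xi$, and $\nabla^{sym}u=0$ on the black hexagons. These are the usual formulas of homogenization theory \cite{JKO94}. Applying $\Xi$ to a pair of potentials shows that $\mu(p)\leq 2\sigma(p)$.

We improve this bound by a power.
\begin{theorem}\label{thmmain}
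There exist $\epsilon>0$ and $C<\infty$ such that for all $p\in(0,1/2)$,
\[\mu(p)\leq C\,(1/2-p)^{\epsilon}\,\sigma(p).\]
\end{theorem}

\begin{remark}
The theorem covers every matrix with a bounded elasticity tensor, since its energy density is at most a constant times $|\nabla^{sym}u|^2$. The proof also covers the network of elastic beams whose energy is \eqref{eqenergy} with $r=1$. It says nothing about an incompressible matrix, or equivalently about the viscosity of a Stokes suspension.
\end{remark}

\begin{remark}
Besides classical facts about planar percolation, we use the main theorem of the recent preprint \cite{DMMY26}, stated as Theorem \ref{thmres} below. We obtain no explicit value of $\epsilon$.
\end{remark}

We do not prove that the exponents exist as limits. Let $\overline S$ and $\underline S$ be the upper and lower limits of $\log\mu(p)/|\log(1/2-p)|$ as $p\uparrow1/2$, and define $\overline s$ and $\underline s$ from $\sigma$ in the same way.
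\begin{corollary}\label{cormain}
These four numbers are finite, $\overline S\leq\overline s-\epsilon$ and $\underline S\leq\underline s-\epsilon$. In particular, $\mu$ and $\sigma$ do not have a common critical exponent.
\end{corollary}

The proof gains a constant factor at each scale, as in the work of Damron, Hanson and Sosoe on chemical distance \cite{DHS21}. The mechanism is the one suggested in \cite{Lim88,Lim89}. We interpolate between the two problems by a penalty which suppresses relative rotations on scales below $r$. We then exhibit a local configuration, called a lever, in which a cluster lying between two others feels a torque when those two are displaced relative to each other. The first-passage time around an annulus is tight, so there is a circuit with boundedly many white sites. These sites can be chosen to have five arms, and it follows that with high probability each of them is bypassed by levers. Consequently, halving $r$ lowers the energy by a fixed fraction. The places where this picture fails are handled by slowly varying weights.

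Section \ref{secpre} collects estimates on arms and resistances. Levers are analyzed in Section \ref{seclever}, and Section \ref{seccirc} shows that they are abundant. The energy is lowered in Section \ref{secdecay}. Section \ref{secproof} finishes the proofs.

\section{Preliminaries}\label{secpre}
\subsection{Notation and three discrete lemmas}
We identify $\mathbb{R}^2$ with $\mathbb{C}$. Distances and diameters refer to the norm $\|x+ye^{i\pi/3}\|=\max(|x|,|y|)$, unless they are written with $|\cdot|$. Let $B(z,n)$ be the box of sites within distance $n$ of $z$, and let $A(z;m,n):=B(z,n)\setminus B(z,m)$. We omit $z$ when $z=0$. A number is \textbf{dyadic} if it is a power of $2$. We write $P=P_{1/2}$ and $E=E_{1/2}$. The constants $c,C\in(0,\infty)$ may change from line to line.

Each edge $e$ has a fixed orientation, $z_e$ is its midpoint, and $\nabla f(e)$ is the increment of $f$ along $e$. For a subgraph $G$, put $\D(f;G):=\sum_{e\in G}|\nabla f(e)|^2$. Let $\F$ be the space of real or complex functions on $\V$ which are constant on each black cluster. A minimizer of $\D$ in $\F$ with prescribed values is harmonic on the graph in which the black clusters are contracted, and so obeys the maximum principle. Circuits are self-avoiding. For a circuit $\Gamma$, let $[\Gamma]$ be the part of $\mathcal{T}$ in the closed region bounded by $\Gamma$, and let $\F(\Gamma)$ consist of the functions in $\F$ that vanish on and outside $\Gamma$.

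A \textbf{motion} is a family $\bu=(u_x)_{x\in\V}$ of infinitesimal rigid motions $u_x(w)=a(x)+i\omega(x)w$, where $a\in\F$ is complex and $\omega\in\F$ is real. Its jump across $e$ is $J\bu(e):=\nabla a(e)+i\nabla\omega(e)z_e$, and its energy at scale $r$ is
\begin{equation}\label{eqenergy}
\En_r(\bu;G):=\sum_{e\in G}\left(|J\bu(e)|^2+r^2|\nabla\omega(e)|^2\right).
\end{equation}
We omit $G$ when the sum is over all edges.

We regard each white cluster of a box as a network of unit resistors. Effective resistance is a metric on it, and the diameter for this metric is called the \textbf{resistance diameter}. We often use the fact that a unit current flow is the mean of a random self-avoiding path, which uses each edge with probability equal to the absolute value of the current; see \cite{LP16}. A white cluster of $B(z,n)$ is \textbf{large} if its diameter is at least $n$. Let $\Theta(B(z,n))$ be the sum of the resistance diameters of the large clusters. A family of sub-boxes of a box $B$ \textbf{covers} a white cluster of $B$ if every edge of that cluster lies in a large cluster of one of the sub-boxes.

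\begin{lemma}\label{lemcover}
The resistance diameters of the clusters covered by a family $\mathcal{W}$ have sum at most $\sum_{W\in\mathcal{W}}\Theta(W)$. If $m$ divides $n$, then the boxes $B(z',m)\subseteq B(z,n)$ with $z'\in z+m\V$ cover each white cluster of $B(z,n)$ of diameter at least $m$.
\end{lemma}
\begin{proof}
Two sites of a covered cluster are joined by a chain of distinct large clusters of sub-boxes, consecutive ones sharing a site. Different covered clusters use different large clusters. So the first claim follows from the triangle inequality and Rayleigh monotonicity. For the second, each edge of the cluster lies in a connected subset of diameter exactly $m$, and such a subset fits in one of the sub-boxes.
\end{proof}

\begin{lemma}\label{lemfill}
Let $\Gamma$ be a circuit in a box $B$ with at most $N$ white sites. Suppose that each white cluster of $B$ containing two of them has resistance diameter at most $\rho$. Let $f$ be a function on $[\Gamma]$ with $\nabla f=0$ on edges between black sites, and $|\nabla f|\leq d$ on the edges of $\Gamma$. Then there is $\psi\in\F(\Gamma)$ such that
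\[\D(f-\psi;[\Gamma])\leq C(N)(1+\rho)d^2.\]
\end{lemma}
\begin{proof}
Call the white sites of $\Gamma$ terminals. Let $G$ be a white component of $[\Gamma]$ with at least two terminals, and let $y\in G$. Send a unit current in $B$ from $y$ to a terminal of $G$, and stop the associated random path at the first terminal it meets. The stopped path stays in $G$, and it ends at some terminal $t(y)$ with probability at least $1/N$. So the resistance in $G$ between $y$ and $t(y)$ is at most $N^2\rho$. If $y,y'$ are adjacent, then $t(y),t(y')$ are at resistance at most $2N^2\rho+1$. Since $G$ is connected, any two of its terminals are at resistance at most $N(2N^2\rho+1)$ in $G$.

Consider the network whose vertices are the triangles inside $\Gamma$, two triangles being adjacent if their common side has a white endpoint. Rotating $\nabla f$ by a right angle gives a flow $\vartheta$ on this network. Its divergence is bounded by $3d$, is carried by at most $2N$ triangles having a terminal as a corner, and sums to zero on each component. The triangles around a white site are connected in the network. So by the first paragraph there is a flow $\vartheta'$ with the same divergence and with energy at most $C(N)(1+\rho)d^2$. By planarity, the divergence-free flow $\vartheta-\vartheta'$ is the rotated gradient of some $\psi\in\F(\Gamma)$.
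\end{proof}

For $z\in\mathbb{C}$, define
\[\lambda(z,n):=\min\sum_{x}\mathbb{P}(x\in\gamma)^2,\]
where, for the given coloring, the minimum is over all laws $\mathbb{P}$ of a white path $\gamma$ from $\{|w-z|\leq n\}$ to $\{|w-z|\geq2n\}$. If there is no such path, $\lambda(z,n):=\infty$.

Suppose that $f$ is a real function on $[\Gamma]$, that $\nabla f=0$ on edges between black sites, and that $f=0$ on an arc of $\Gamma$ and $f=1$ on the other sites of $\Gamma$. For $t\in(0,1)$, the interface between $\{f\leq t\}$ and $\{f>t\}$ contains a dual path joining the two edges of $\Gamma$ on which $f$ changes. Each edge crossed by this path has a white endpoint, and these white sites form a connected set $\gamma_t$.
\begin{lemma}\label{lemlevel}
If every $\gamma_t$ meets both $\{|w-z|\leq n\}$ and $\{|w-z|\geq 2n\}$, then the edges with $|z_e-z|\geq n-2$ contribute at least $c\lambda(z,n)$ to $\D(f;[\Gamma])$.
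\end{lemma}
\begin{proof}
Choose $t$ uniformly and take a minimal crossing in $\gamma_t$. It contains $x$ with probability at most $\sum_{e\ni x}|\nabla f(e)|$.
\end{proof}

\subsection{Arm events}
We use the RSW, Harris and BK inequalities freely. For the facts below see \cite{Kes87,KSZ98,SW01} and Sections 4, 5 and 7 of \cite{Nol08}. Let $\A(m,n)$ be the event that $A(m,n)$ is crossed by five disjoint arms colored black, white, black, white, white in cyclic order. Then
\begin{equation}\label{eqfive}
P(\A(m,n))\leq C(m/n)^2.
\end{equation}
The same bound holds for three disjoint monochromatic arms, of any colors, in a half-plane. Six disjoint monochromatic arms, not all of the same color, have probability at most $C(m/n)^{2+c}$. Since the correlation length is $(1/2-p)^{-4/3+o(1)}$, we also have
\begin{equation}\label{eqexp}
P_p(0\text{ is joined to distance $n$ by a black path})\leq C\exp\left(-cn(1/2-p)^{3/2}\right).
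\end{equation}

For $0\le j\le5$, let $\Sigma_j$ be the sector of half-angle $\pi/12$ around the ray of angle $j\pi/3$. We call it black if $j$ is even and white if $j$ is odd. Given $b$, the \textbf{gates} are the twelve sets $\Sigma_j\cap A(b/2,b)$ and $\Sigma_j\cap A(2b,4b)$. A path is \textbf{guided} by $\Sigma_j$ if it has the color of $\Sigma_j$ and its sites in $A(b/2,b)\cup A(2b,4b)$ belong to $\Sigma_j$. Let $\A_b(m,n)$ be the event that each of $A(m,b)$ and $A(2b,n)$ is crossed by five disjoint paths guided by $\Sigma_0,\Sigma_1,\Sigma_2,\Sigma_3,\Sigma_5$. We need Kesten's separation of arms in the following form.

\begin{lemma}\label{lemsep}
For each $\eta>0$ there is $c(\eta)>0$ such that, for all large $m$, all $b\in[256m,n/256]$, and each event $F$ determined by the sites outside $A(b/8,16b)$,
\[P(F\cap\A_b(m,n))\geq c(\eta)\left(P(F\cap\A(m,n))-\eta(m/n)^2\right).\]
\end{lemma}
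\begin{proof}
Let $\eta'>0$. By the separation lemma (Lemma 15 of \cite{Nol08}, as used in the proof of Theorem 11 there), the following holds outside an event of probability $\eta'$ determined by $A(b/32,64b)$. Every family of disjoint arms crossing $A(m,b/8)$ can be made well-separated at its outer end, and every family crossing $A(16b,n)$ can be made well-separated at its inner end, with a separation parameter depending only on $\eta'$. By independence and \eqref{eqfive}, the exceptional event meets $\A(m,n)$ with probability at most $C\eta'(m/n)^2$. Take $\eta'=\eta/C$.

Well-separated arms are extended through the gates, at a cost $c(\eta)$, by RSW and the FKG inequality for locally monotone events (Proposition 12 and Lemma 13 of \cite{Nol08}). The extensions use only sites of $A(b/8,16b)$. So this step can be performed conditionally on all the other sites, and these determine $F$.
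\end{proof}

\subsection{Resistance of critical clusters}
The following result is due to \DJ{}ankovi\'c, Markering, Miller and Yuan.
\begin{theorem}[part of Theorem 1.1 in \cite{DMMY26}]\label{thmres}
There are constants $q_n>0$ with the following property. For each $j$, equip the cluster of $B(n)$ having the $j$-th largest Euclidean diameter with its resistance metric divided by $q_n$, and with the map $x\mapsto x/n$. Under $P$ it converges in law as $n\to\infty$, in the Gromov--Hausdorff topology for compact metric spaces carrying a continuous map to the plane.
\end{theorem}

The number of macroscopic clusters is tight, and the limiting maps are uniformly continuous. Hence for each $\eta>0$ there is $M$ such that for all large $n$, with probability at least $1-\eta$,
\begin{equation}\label{eqtight}
\begin{gathered}
\Theta(B(n))\leq Mq_n,\text{ and any two sites of a white cluster of $B(n)$}\\
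\text{at distance at least $n/100$ are at resistance at least $q_n/M$.}
\end{gathered}
\end{equation}
This is all that we take from \cite{DMMY26}. Tail bounds similar to the next ones are also proved there; we deduce the precise forms we need from \eqref{eqtight}.

\begin{proposition}\label{propres}
Let $m$ and $n$ be dyadic.
\begin{enumerate}
\item There is $\alpha>0$ such that $c(n/m)^{\alpha}\leq q_n/q_m\leq C(n/m)^C$ for $1\le m\leq n$.
\item For $t,y\geq1$ and all $n$ large enough in terms of $y$, $P(\lambda(z,n)<q_n/y)\leq C(t)y^{-t}$.
\item For each $t\geq1$, $\sup_nE[(\Theta(B(n))/q_n)^t]<\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that $q_{4n}/\lambda(z,n)$ is tight. By Menger's theorem and BK, with probability close to one there are two sets of at most $N$ sites, in the inner and outer thirds of $\{n\leq|w-z|\leq2n\}$, each of which meets every white crossing. A random crossing visits some pair of sites from these two sets with probability at least $N^{-2}$. Conditioning on this event gives a unit flow between the two sites, of energy at most $CN^4\lambda(z,n)$. Now apply \eqref{eqtight} in a box of radius $4n$.

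With probability bounded below, $B(n)$ has a white left-right crossing. Comparing the resistances between its endpoints in $B(n)$ and in $B(2n)$ gives $q_{2n}\leq Cq_n$. Also with probability bounded below, a white path joins $B(n/8)$ to the boundary of $B(2n)$. The resistance between its endpoints is at least $c\lambda(0,n/4)$, which gives $q_n\leq Cq_{2n}$. In particular the upper bound in (1) holds.

Let $n=Dm$ with $m$ and $D$ large. Call $z'\in m\V$ resistive if $\lambda(z',2m)\geq\delta q_m$. These events have a bounded range of dependence, and their probabilities are close to one if $\delta$ is small. By the Peierls argument, except with probability $CD^2e^{-cD}$, every path of diameter at least $n/2$ in a given box of radius $4n$ comes within Euclidean distance $m$ of at least $cD$ resistive points. Suppose that this holds, and let $\gamma$ be a random white path of this kind. Let $\pi(z')$ be the probability that $\gamma$ comes that close to $z'$. If $z'$ is resistive, then the sum of $\mathbb{P}(x\in\gamma)^2$ over $|x-z'|\leq5m$ is at least $\pi(z')^2\delta q_m$. By the Cauchy--Schwarz inequality,
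\begin{equation}\label{eqpeierls}
\sum_x\mathbb{P}(x\in\gamma)^2\geq cq_mD^2/V,
\end{equation}
where $V$ is the number of points of $m\V$ within Euclidean distance $m$ of some white path of diameter at least $n/2$ in the box.

Since $V\leq CD^2$, we get $\lambda(z,n)\geq cD^{-C}q_n$ except with probability $CD^2e^{-cD}$. This proves (2). By RSW, $EV\leq CD^{2-c}$. Apply \eqref{eqpeierls} to the current flow between the endpoints of a white crossing of $B(n)$, and compare with \eqref{eqtight}. We get $q_{Dm}\geq cD^cq_m\geq2q_m$ for a large fixed $D$ and all large $m$. This completes (1).

For (3) we may assume $t>\max(2,2/\alpha)$. Let $x_n$ be the $L^t$ norm of $\Theta(B(n))/q_n$. By Lemma \ref{lemcover}, $\Theta(B(Dn))$ is at most a sum of $(2D-1)^2$ copies of $\Theta(B(n))$, which split into nine families of independent variables. Rosenthal's inequality for nonnegative variables \cite{Ros70} and (1) give
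\[x_{Dn}\leq C(t)D^{-\alpha}\left(D^{2/t}x_n+D^2E[\Theta(B(n))]/q_n\right).\]
By \eqref{eqtight}, $E[\Theta(B(n))]/q_n\leq M(\eta)+\sqrt{\eta}\,x_n$ for large $n$. Choosing $D$ large and then $\eta$ small, we obtain $x_{Dn}\leq x_n/2+C'(t)$ for all large $n$. Each $x_n$ is finite, so the sequence is bounded.
\end{proof}

\section{Levers}\label{seclever}
Let $L$ be a large dyadic number. Let $\mathcal{G}$ be the plane graph formed by the polygon with vertices
\[4-4i,\quad 4,\quad (\tfrac12+2i)L,\quad(-\tfrac12+2i)L,\quad-4,\quad-4-4i\]
and the segments $[-4,4]$, $[1,1-4i]$, $[-1,-1-4i]$ and $[0,iL]$. Mark the six points $\pm2$, $\pm1-2i$ and $\pm4-2i$. Removing them splits $\mathcal{G}$ into an upper piece, a lower piece, and a middle piece containing $[0,iL]$; see Figure \ref{fig1}.

\begin{figure}
\begin{center}
\begin{tikzpicture}[scale=0.38]
\draw[very thick] (4,-4)--(4,0)--(6,9)--(-6,9)--(-4,0)--(-4,-4)--cycle;
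\draw[very thick] (-4,0)--(4,0) (1,0)--(1,-4) (-1,0)--(-1,-4) (0,0)--(0,5);
\draw[dashed] (-6,-2)--(6,-2);
\draw[dashed] (-2,-2)--(-2,1)--(-3.3,7)--(3.3,7)--(2,1)--(2,-2);
\foreach \x/\y in {2/0,-2/0,1/-2,-1/-2,4/-2,-4/-2}
  {\draw[fill=white] (\x,\y) circle (0.28);}
\node at (6.3,5) {$X$};
\node at (5,-3.8) {$Y$};
\node at (0.9,4) {$Z$};
\end{tikzpicture}
\caption{The graph $\mathcal{G}$ and its marked points, not to scale. The dashed white lines are used in Section \ref{seccirc} to keep the three clusters apart.}\label{fig1}
\end{center}
\end{figure}

Given a site $z_0$, a dyadic $\ell$ and a unit complex number $\zeta$, put $T(w):=z_0-i\zeta\ell w$. A \textbf{lever} with center $z_0$, size $\ell$ and direction $\zeta$ is a subgraph of $\mathcal{T}$ with the following properties.
\begin{itemize}
\item It is the image of $\mathcal{G}$ under a homeomorphism that sends each $w$ to within Euclidean distance $\ell(1+|w|)/100$ of $T(w)$.
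\item The marked points are sent to white sites, and all its other sites are black.
\item If $X$, $Y$, $Z$ are the black clusters containing the upper, lower and middle pieces, then $Z\neq X$ and $Z\neq Y$.
\end{itemize}
Let $\Gamma$ be its outer circuit. The image of $[-4,4]$ divides $[\Gamma]$ into a small part $[\Gamma_0]$, corresponding to $\{\mathrm{Im}\,w\leq0\}$, and a large part $[\Gamma_1]$. Let $\Gamma_2$ be the circuit corresponding to the rectangle with corners $\pm1$ and $\pm1-4i$. Note that being a lever depends only on the colors in $[\Gamma]$.

Put $\kappa:=L^{1/5}$. The position $(z_0,\ell,\zeta)$, and any lever in this position, is \textbf{regular} if
\begin{itemize}
\item the white clusters of $B(z_0,8\ell)$ of diameter at least $\ell$ have resistance diameter at most $\kappa q_{\ell}$;
\item the white clusters of $B(z_0,4L\ell)$ of diameter at least $L\ell/4$ have resistance diameter at most $\kappa q_{L\ell}$;
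\item $\lambda(T(1-2i),\ell/2)\geq q_{\ell}/\kappa$ and $\lambda(z_0,L\ell/4)\geq q_{L\ell}/\kappa$.
\end{itemize}
By Lemma \ref{lemcover} and Proposition \ref{propres}, for each $t$ and all $\ell$ large enough in terms of $L$,
\begin{equation}\label{eqregular}
P\left((z_0,\ell,\zeta)\text{ is not regular}\right)\leq C(t)L^{-t}.
\end{equation}

The next proposition says that turning $Z$ detects a relative displacement of $X$ and $Y$.
\begin{proposition}\label{proplever}
Let $L$ be large, let $\ell$ be large in terms of $L$, and let $r\geq L\ell$. For each regular lever with $X\neq Y$ there are $\Pi\in\mathbb{C}$ and a motion $\bv$, vanishing on and outside $\Gamma$, such that
\[|\Pi|\geq\ell q_{\ell},\qquad|\arg(\Pi/\zeta)|\leq\pi/5,\qquad\En_r(\bv)\leq C\kappa r^2q_{L\ell},\]
and such that for all $f\in\F$,
\begin{equation}\label{eqpair}
\Big|\sum_e\overline{\nabla f(e)}\,J\bv(e)-i\,\overline{(f(Y)-f(X))}\,\Pi\Big|\leq C\,\En_r(\bv)^{1/2}\max_{e\in[\Gamma]}|\nabla f(e)|.
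\end{equation}
\end{proposition}
\begin{proof}
The constants in this proof do not depend on $L$. Sums are over the edges of $[\Gamma]$, and $\D(\cdot,\cdot)$ is the corresponding bilinear form. Let $X'$ be the union of $X$ and the four white sites of $\Gamma_0$, each of which is adjacent to $X$. Let $\mathscr{H}$ consist of the functions in $\F(\Gamma)$ that vanish on $X'$. Note that $\mathbf{1}_Z\in\mathscr{H}$.

Let $v$ be the function of least energy on $[\Gamma]$ in $\mathbf{1}_Y+\mathscr{H}$, so that $\D(v,g)=0$ for all $g\in\mathscr{H}$. Let $h\in\mathscr{H}$ have least energy subject to $h=1$ on $Z$. Both functions take values in $[0,1]$. Define
\[\Pi:=\sum_e\nabla v(e)\nabla h(e)(z_e-z_0).\]
The cluster $Y$ cannot cross $\Gamma_1$, so it does not meet $[\Gamma_1]$. By uniqueness of minimizers,
\begin{equation}\label{eqprop}
v=v(Z)\,h\quad\text{on }[\Gamma_1].
\end{equation}

The white sites of $\Gamma_0$ are at mutual distances at least $\ell$. The two white sites of $\Gamma_1$ lie on the outer white boundary of $Z$, which has diameter at least $L\ell/4$. Lemma \ref{lemfill} and minimality therefore give
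\begin{equation}\label{equpper}
\D(v;[\Gamma_0])+\D(h;[\Gamma_0])\leq C\kappa q_{\ell},\qquad\D(h)\leq C\kappa q_{L\ell}.
\end{equation}
Each level line of $h$ in $[\Gamma_1]$ starts near $z_0$ and goes around the image of $[0,iL]$. By Lemma \ref{lemlevel} and \eqref{equpper},
\begin{equation}\label{eqfar}
\sum_{|z_e-z_0|\geq L\ell/5}|\nabla h(e)|^2\geq cq_{L\ell}/\kappa\geq c\,\D(h)/\kappa^2.
\end{equation}

Next we bound $I:=v(Z)\D(h)$ from below. The function $v_0:=v-v(Z)h$ is the minimizer with values $1$ on $Y$ and $0$ on $X'\cup Z$. Since $\D(v,h)=0$ and $\D(v_0,h-\mathbf{1}_Z)=0$,
\[I=-\D(v_0,h)=-\D(v_0,\mathbf{1}_Z)=\sum_{x\in Z}\sum_{y\sim x}v_0(y).\]
Let $v_2$ be the minimizer on $[\Gamma_2]$ with value $1$ on $Y$, and value $0$ on $Z$ and at the two white sites of $\Gamma_2$. As $X'$ does not meet $[\Gamma_2]$, the maximum principle gives $v_0\geq v_2$ there. The energy of $v_2$ equals its flux into the set where it is prescribed to vanish, and the two white sites receive at most $12$ of this flux. The level lines of $v_2$ join these two sites. Using Lemma \ref{lemlevel} and $q_\ell\to\infty$, we get
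\begin{equation}\label{eqflux}
I\geq\D(v_2;[\Gamma_2])-12\geq cq_{\ell}/\kappa.
\end{equation}

Write $\Pi=\Pi'+\Pi''$, where $\Pi'$ is the sum over $|z_e-z_0|>20\ell$. These edges belong to $[\Gamma_1]$ and satisfy $|\arg((z_e-z_0)/\zeta)|\leq\pi/6$. By \eqref{eqprop}, their coefficients are $v(Z)|\nabla h(e)|^2\geq0$. So $\Pi'$ lies in the same cone, and by \eqref{eqfar},
\[|\Pi'|\geq cL\ell I/\kappa^2=c\kappa^3\ell I.\]
On the other hand, \eqref{eqprop}, \eqref{equpper} and \eqref{eqflux} give
\[|\Pi''|\leq20\ell(I+C\kappa q_{\ell})\leq C\kappa^2\ell I.\]
For large $L$, the two claims about $\Pi$ follow.

Finally let $\bv$ be the motion that assigns $w\mapsto g(x)+ih(x)(w-z_0)$ to the site $x$. Here the complex function $g\in\mathscr{H}$ is chosen so that $J\bv=\nabla g+i(z_e-z_0)\nabla h$ is orthogonal to $\nabla\mathscr{H}$. An orthogonal projection does not increase the norm, so $\En_r(\bv)\leq Cr^2\D(h)\leq C\kappa r^2q_{L\ell}$. Also $\sum_e\nabla v(e)J\bv(e)=i\Pi$. On $[\Gamma]$, the function
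\[f-f(X)-(f(Y)-f(X))v\]
is the sum of an element of $\mathscr{H}$ and a function supported on the four sites of $X'\setminus X$. The latter is bounded by $\max|\nabla f|$. This proves \eqref{eqpair}.
\end{proof}

\section{Circuits bypassed by levers}\label{seccirc}
We first build six levers in $A(b,2b)$, for a large dyadic $b$ and $\ell=b/(1024L)$. Make the following drawing in $A(b/2,4b)$, depending on $b$ only through scaling. Draw the axes of the three black sectors in black. In each of the three parts of $A(b,2b)$ between them, place two copies $T(\mathcal{G})$ of size $\ell$ with perpendicular directions. By black polygonal arcs, join their upper pieces to one of the adjacent axes and their lower pieces to the other. In each copy, draw in white the images of the segment $[-5-2i,5-2i]$ and of the polygonal arc through
\[-2-2i,\quad-2+i,\quad(-\tfrac14+\tfrac32i)L,\quad(\tfrac14+\tfrac32i)L,\quad2+i,\quad2-2i.\]
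Draw the axis of each white sector in white, rerouted inside $A(b,2b)$ so that it runs along the two white segments. We arrange that black and white lines meet only at the marked points, that black vertices have degree at most three, and that the lines leave the neighborhood of each center in distinct directions. We also keep the boxes $B(z_0,4L\ell)$ inside $A(b,2b)$.

Let $\mathcal{L}(b)$ be the event that there are levers in all six positions, and three connected black sets in $A(b,2b)$ such that
\begin{itemize}
\item every black crossing of $A(b,2b)$ meets one of the three sets;
\item for any two of the sets, there are two of the levers, with perpendicular directions, whose upper pieces lie in one set and whose lower pieces lie in the other.
\end{itemize}
This event depends only on $A(b,2b)$. Let $\mathcal{L}'(b)$ be the event that, in addition, $A(b/2,4b)$ is crossed by six disjoint paths guided by $\Sigma_0,\dots,\Sigma_5$.

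\begin{lemma}\label{lemdraw}
There is an integer $C_0$ such that $P(\mathcal{L}'(b))\geq L^{-C_0}$ for all large $L$ and all $b$ large enough in terms of $L$.
\end{lemma}
\begin{proof}
Cover the lines by chains of overlapping rectangles of bounded aspect ratio, as usual. We take the size of a rectangle to be a small constant times the sum of $\ell$ and its distance to the nearest center, so $O(\log L)$ rectangles suffice. Black and white rectangles are disjoint, except at each marked point, where one of each color form a cross and overlap in a central square.

We ask that each rectangle be crossed in its own color, except that the crossing of the black rectangle of a cross may contain one white site. It then contains exactly one, where it meets the white crossing. These crossings together realize $\mathcal{L}'(b)$. Indeed, a white circuit separates each middle piece from the other two, and the black lines contain a circuit around $B(b)$ whose only white sites are three marked ones.

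The event required in a cross of size $n$ has probability at least $c$. This is the standard second moment bound for pivotal sites (see, e.g., \cite{GS15}). Count the white sites in the middle of the central square from which four alternating arms run inside the rectangles to the four ends of the cross. By separation and quasi-multiplicativity, this number has mean at least $cn^2\pi_4(n)$ and second moment at most $C(n^2\pi_4(n))^2$, where $\pi_4$ is the four-arm probability.

Given the colors in the central squares, all our events are increasing for the order that favors black in the black rectangles and white in the white ones. Apply the Harris inequality conditionally, and then use the independence of the central squares. The probability of the intersection is at least $c^{O(\log L)}$.
\end{proof}

Say that $b$ is \textbf{useful} if $\mathcal{L}(b)$ occurs and its six positions are regular.
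\begin{lemma}\label{lemfive}
Let $\eta>0$. For all large $L$ there is a dyadic $D$ such that, for all large dyadic $m$,
\[P\left(\A(m,Dm)\text{ occurs and no dyadic $b\in[2m,Dm/4]$ is useful}\right)\leq3\eta D^{-2}.\]
\end{lemma}
\begin{proof}
Let $j_*:=L^{C_0+1}$, $D:=256^{j_*+1}$, $n:=Dm$, and $b_j:=256^jm$ for $1\leq j\leq j_*$. Let $F$ be the event that no $\mathcal{L}(b_i)$ occurs, and $F_j\supseteq F$ the event that none with $i\neq j$ occurs.

Suppose that $\A_{b_j}(m,n)$ and $\mathcal{L}'(b_j)$ occur, and that each gate is crossed from side to side in its own color. Then $\A(m,n)$ occurs. Given the sites outside the gates, these events are increasing for the order that favors the color of each gate. Moreover, the conditional probabilities of $F_j\cap\A_{b_j}(m,n)$ and of $\mathcal{L}'(b_j)$ depend on disjoint sets of sites. So the Harris inequality and Lemmas \ref{lemsep} and \ref{lemdraw} give
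\[P(F_j\cap\mathcal{L}(b_j)\cap\A(m,n))\geq c(\eta)L^{-C_0}\left(P(F\cap\A(m,n))-\eta D^{-2}\right).\]
The events on the left are disjoint. Summing over $j$ and using \eqref{eqfive}, we obtain
\[P(F\cap\A(m,n))\leq\left(\eta+\frac{C}{c(\eta)L}\right)D^{-2}.\]
By independence, \eqref{eqfive} and \eqref{eqregular}, the probability that $\A(m,n)$ occurs and one of the $6j_*$ positions is not regular is at most $C(t)j_*L^{-t}D^{-2}$. Take $t=C_0+2$ and $L$ large.
\end{proof}

Let $\mathcal{H}(z,r)$ be the event that $A(z;r,2r)$ contains a circuit around $B(z,r)$ with at most $N$ white sites, such that for each of these white sites $x$:
\begin{itemize}
\item $x$ lies on a white crossing of the annulus, at distance more than $\delta r$ from its boundary and from the other white sites of the circuit;
\item the two neighbors of $x$ on the circuit are joined by black paths in the annulus either to each other, or respectively to the upper and to the lower pieces of two regular levers with perpendicular directions. These levers have size $\ell\geq\delta'r$, and their boxes $B(z_0,4L\ell)$ lie in $B(x,\delta r/2)$.
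\end{itemize}
This event depends only on $A(z;r,2r)$.

\begin{proposition}\label{propcirc}
For each $\eta_0>0$ there are $N,\delta,\delta'$ and an arbitrarily large $L$ such that $P(\mathcal{H}(0,r))\geq1-\eta_0$ for all large dyadic $r$.
\end{proposition}
\begin{proof}
Let $N_*$ be the maximal number of disjoint white crossings of $A(r,2r)$. By Menger's theorem and duality, $N_*$ is also the least number of white sites on a circuit around $B(r)$. This is the usual identity of critical first-passage percolation; compare \cite{KZ97} and Proposition 3 of \cite{JY19}. By BK we can fix $N$ with $P(N_*>N)\leq\eta_0/4$. From now on assume $N_*\leq N$.

Among the sets $\mathcal{S}$ of $N_*$ white sites that meet every white crossing, choose one which minimizes the size of the set $\mathcal{I}$ of sites joined to the inner boundary by white paths avoiding $\mathcal{S}$. There is a circuit $\Gamma$ around $B(r)$ whose white sites are exactly $\mathcal{S}$. Each of the $N_*$ disjoint crossings contains exactly one site of $\mathcal{S}$.

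We first keep $\mathcal{S}$ away from the boundary. The probability that a white crossing comes within $\delta_1^{1/4}r$ of a corner of the annulus tends to $0$ with $\delta_1$. Suppose instead that $x\in\mathcal{S}$ is within $\delta_1r$ of the boundary and away from the corners. Take a nearby point of a $\delta_1r$-net of the boundary, and the dyadic half-annuli about it with radii between $4\delta_1r$ and $\delta_1^{1/4}r/4$. Discard those that meet $\mathcal{S}$. What remains consists of at most $N+1$ half-annuli. Each is crossed by two disjoint black parts of $\Gamma$ and by the white crossing through $x$. So this case has probability at most
\[C(N)\,\delta_1^{-1}\,|\log\delta_1|^N\,\delta_1^{3/2}.\]
Fix $\delta_1$ so that the two cases together have probability at most $\eta_0/4$.

Outside these cases, suppose that two sites of $\mathcal{S}$ are within $\delta r$ of each other. Their crossings give four white arms, and $\Gamma$ gives two black arms in each annulus that avoids $\mathcal{S}$. The same argument bounds the probability by $C(N)\delta^{-2}|\log\delta|^N(\delta/\delta_1)^{2+c}$. Fix a dyadic $\delta<\delta_1$ for which this is at most $\eta_0/4$, and exclude this event as well.

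We claim that for each $x\in\mathcal{S}$, two disjoint paths in $\mathcal{I}$ join the inner boundary to neighbors of $x$. If not, then by Menger's theorem a single site $y\in\mathcal{I}$ meets all such paths. The set $(\mathcal{S}\setminus\{x\})\cup\{y\}$ then meets every white crossing and has a smaller $\mathcal{I}$, a contradiction. These two paths lie inside $\Gamma$, and the crossing through $x$ continues outside $\Gamma$. Together with the two adjacent arcs of $\Gamma$, we have five arms from $x$ to distance $\delta r$, colored as in $\A$.

Apply Lemma \ref{lemfive} with $Dm=\delta r/4$ around each of the $C(r/m)^2$ points of $(m/2)\V$ in the annulus. Except with probability $C\eta\delta^{-2}$, there is a useful scale $b$ around the grid point nearest to each $x\in\mathcal{S}$. Choose $\eta$ to make this probability at most $\eta_0/4$. The two black arcs of $\Gamma$ leaving $x$ cross the corresponding annulus of radii $b$ and $2b$. So each meets one of the three sets in the definition of $\mathcal{L}(b)$, and $\mathcal{H}(0,r)$ holds with $\delta'=\delta/(4096LD)$.
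\end{proof}

For $r=2^k$ and $z\in(r/8)\V$, we call $(z,r)$ \textbf{good} if $\mathcal{H}(z,r)$ occurs and all white clusters of $B(z,2r)$ of diameter at least $r/8$ have resistance diameter at most $Mq_r$. Otherwise it is \textbf{bad}. For $w\in\mathbb{C}$, put
\[\beta_k(w):=\sup_{z:\,(z,r)\text{ is bad}}\min\left(1,(2-8\|w-z\|/r)_+\right),\]
with $\sup\emptyset=0$. This function is $8/r$-Lipschitz, and it vanishes unless there is a bad $z$ within $r/4$ of $w$.

\begin{proposition}\label{propbad}
For each $t>0$ we can choose $N,\delta,\delta',L,M$ and $k_0$ so that the following holds. If $4^K(1/2-p)\leq1$, then for each edge $e$,
\[P_p\Big(\sum_{k=k_0}^K\beta_k(z_e)>K/4\Big)\leq Ce^{-tK}.\]
\end{proposition}
\begin{proof}
The event depends on $O(4^K)$ sites, and on these sites the density of $P_p$ with respect to $P$ is bounded. So we may take $p=1/2$. Let $x$ be an endpoint of $e$. For $k\geq k_0$, let $I_k$ be the indicator that $\mathcal{H}(z,2^k)$ fails for one of the boundedly many grid points $z$ within $2^k/4$ of $z_e$. Put $I_k=0$ for $k<k_0$. Then $I_k$ depends only on $A(x;2^{k-1},2^{k+2})$, and $EI_k\leq C\eta_0$.

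Fix such a $z$, and let $r=2^k$. Start with the covering of $B(z,2r)$ by boxes of radius $r/8$ from Lemma \ref{lemcover}. As long as some box has radius $m>1$ and is at distance less than $m$ from $x$, replace it by its nine sub-boxes of radius $m/2$, discarding repetitions. This preserves the covering property. At the end, each box of radius $m>1$ has its center in $m\V$ and is at distance between $m$ and $20m$ from $x$. The boxes of radius $1$ are within distance $20$.

Let $q_{2^j}\xi_j$ be the sum of $\Theta$ over all boxes of radius $2^j$ with these properties. The moments of $\xi_j$ are bounded uniformly in $j$. The resistance diameters in the definition of good are at most
\[\sum_{j\leq k}q_{2^j}\xi_j\leq Cq_r\sum_{j\leq k}2^{-\alpha(k-j)}\xi_j.\]
If this exceeds $Mq_r$, then $\xi_j>cM2^{\alpha(k-j)/2}$ for some $j\leq k$. Hence
\[\sum_{k=k_0}^K\beta_k(z_e)\leq\sum_{j=0}^K(I_j+\nu_j),\qquad\text{where }\nu_j:=\#\{i\geq0:\xi_j>cM2^{\alpha i/2}\}.\]
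Let $t':=4t+4$. For $\eta_0$ small and $M$ large, $E\exp(8t'(I_j+\nu_j))\leq2$ for all $j$. The variables $I_j+\nu_j$ with $j$ in a fixed residue class modulo $8$ depend on disjoint sets of sites. By the H\"older and Markov inequalities, the probability in question is at most $2^{K+1}e^{-t'K/4}\le 2e^{-tK}$.
\end{proof}

\section{Decay of the energy}\label{secdecay}
Let $r=2^k$ and $z\in(r/8)\V$. Write $B_z:=B(z,2r)$. We partition the edges periodically into tiles $Q_z$, assigning each edge to a grid point nearest to its midpoint. The form $\En_r$ defines a real inner product on the motions that vanish outside $B(z,2r-1)$. Let $\mathsf{P}_z\bu$ be the orthogonal projection of a motion $\bu$ on this space, and put
\[g_z:=\En_r(\mathsf{P}_z\bu),\qquad h_z:=r^2\D(\omega;B_z).\]
Thus $g_z$ is the energy that can be released by a local change, and $h_z$ is the penalty on rotations.

\begin{proposition}\label{proplocal}
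There is $C_1=C_1(N,\delta,\delta',L,M)$ such that, if $r$ is large and $(z,r)$ is good, then for every motion $\bu$,
\[\En_r(\bu;Q_z)\leq C_1\left(g_z+h_z+\frac{\En_r(\bu;B_z)}{\log r}\right).\]
\end{proposition}
\begin{proof}
Here constants may depend on the listed parameters. We may assume $z=0$. Let $\Delta_0^2$ denote the expression in parentheses. On $B_0$ we have $|J\bu-\nabla a|\leq Cr|\nabla\omega|$. For each motion $\bv$ vanishing outside $B(2r-1)$, the inner product of $\bu$ and $\bv$ is at most $(g_0\En_r(\bv))^{1/2}$ in absolute value. Therefore
\begin{equation}\label{eqvar}
\Big|\mathrm{Re}\sum_e\overline{\nabla a(e)}\,J\bv(e)\Big|\leq C\Delta_0\,\En_r(\bv)^{1/2}.
\end{equation}
Let $f\in\F$ minimize $\D(f;B_0)$ subject to $f=a$ outside $B(2r-1)$. Taking for $\bv$ the translations $a-f$, we get $\D(a-f)\leq C\Delta_0^2$. So \eqref{eqvar} also holds with $f$ in place of $a$, and it suffices to prove $\D(f;Q_0)\leq C\Delta_0^2$.

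Let $e$ be an edge at distance at least $\delta r/4$ from the boundary of $B_0$, and let $x$ be an endpoint. By the maximum principle, for $2\leq n\leq\delta r/8$ the oscillation of $f$ on the boundary circuit of $B(x,n)$ is at least $|\nabla f(e)|$. So this circuit carries energy at least $c|\nabla f(e)|^2/n$. Summing over $n$,
\begin{equation}\label{eqedge}
|\nabla f(e)|^2\leq C\D(f;B_0)/\log r\leq C\Delta_0^2.
\end{equation}

Let $\Gamma$ be the circuit given by $\mathcal{H}(0,r)$. Let $d$ be the difference of the values of $f$ at the two neighbors on $\Gamma$ of one of its white sites. If these neighbors are in the same black cluster, then $d=0$. Otherwise Proposition \ref{proplever} applies to the two levers. Since $\delta'r\leq\ell\leq L\ell\leq r$, it gives $|\Pi|\geq crq_r$ and $\En_r(\bv)\leq Cr^2q_r$ for each. By \eqref{eqpair}, \eqref{eqvar} and \eqref{eqedge},
\[|\mathrm{Re}(i\bar d\,\Pi)|\leq C\Delta_0\,r\sqrt{q_r}\]
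for both values of $\Pi$. The angle between these two values lies in $[\pi/10,9\pi/10]$. Hence
\[|d|\leq C\Delta_0/\sqrt{q_r}.\]

Define $f'$ by replacing the value of $f$ at each white site of $\Gamma$ by its value at a neighbor on $\Gamma$. Then $\D(f-f')\leq C\Delta_0^2$ by \eqref{eqedge}, and $|\nabla f'|\leq C\Delta_0/\sqrt{q_r}$ on $\Gamma$. Lemma \ref{lemfill} with $\rho=Mq_r$ gives $\psi\in\F(\Gamma)$ such that $\D(f'-\psi;[\Gamma])\leq C\Delta_0^2$. By minimality of $f$,
\[\D(f;Q_0)\leq\D(f;[\Gamma])\leq\D(f-\psi;[\Gamma])\leq C\Delta_0^2.\qedhere\]
\end{proof}

We now relax all the boxes at once. For a small absolute constant $\tau$, fixed in the next proof, put
\[\mathsf{R}_k\bu:=\bu-\tau\sum_{z\in(r/8)\V}\mathsf{P}_z\bu.\]
This operation does not involve the parameters in the definition of good. The boxes $B_z$ have bounded overlap, so there is an absolute constant $C_2$ such that
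\begin{equation}\label{eqcrude}
\En_{r/2}(\mathsf{R}_k\bu;B(x,n))\leq C_2\,\En_r(\bu;B(x,n+4r)).
\end{equation}

Fix $K$. The random fields below commute with translations by $2^K\V$. For such a field indexed by edges or by grid points, $\sum^*$ denotes the $E_p$-expectation of its sum over one period, divided by $4^K$. For $\theta\in(0,1)$ and $k\leq K$, define
\[W_k:=\exp\Big(-\theta\sum_{j=k+1}^K\beta_j\Big),\qquad\mathbf{E}_k(\bu):=\sum\nolimits^*_eW_k(z_e)\,\En_{2^k}(\bu;e).\]

\begin{proposition}\label{propstep}
There are $\theta>0$ and $k_1$, depending only on $N,\delta,\delta',L,M$, such that
\[\mathbf{E}_{k-1}(\mathsf{R}_k\bu)\leq e^{-\theta/2}\,\mathbf{E}_k(\bu)\]
whenever $k_1\leq k\leq K$ and $(J\bu,\nabla\omega)$ is square integrable and commutes with translations by $2^K\V$.
\end{proposition}
\begin{proof}
In this proof $c$ and $C$ are absolute. Write $W=W_k$, $\mathbf{E}=\mathbf{E}_k(\bu)$, $\bu'=\mathsf{R}_k\bu$, and
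\[\mathbf{g}:=\sum\nolimits^*_zW(z)g_z,\qquad\mathbf{h}:=\sum\nolimits^*_zW(z)h_z.\]
Since $\log W$ is $8\theta/r$-Lipschitz, $W=(1+O(\theta))W(z)$ on $B_z$. So the $W$-weighted inner product of $\bu$ and $\mathsf{P}_z\bu$ is at least
\[W(z)\left(g_z-C\theta\sqrt{g_z\,\En_r(\bu;B_z)}\right)\geq W(z)\left(g_z/2-C\theta^2\En_r(\bu;B_z)\right).\]
Expanding the square and using bounded overlap,
\[\sum\nolimits^*_eW(z_e)\En_r(\bu';e)\leq(1+C\theta^2)\mathbf{E}-(\tau-C\tau^2)\mathbf{g}.\]
Fix $\tau$ with $C\tau\leq1/2$. Replacing $r$ by $r/2$ lowers the left side by $\frac34r^2\sum^*_eW(z_e)|\nabla\omega'(e)|^2$, where $\omega'$ is the rotation field of $\bu'$. Moreover $\mathbf{h}$ is at most $C$ times this quantity plus $C\mathbf{g}$. Hence
\[\mathbf{E}':=\sum\nolimits^*_eW(z_e)\En_{r/2}(\bu';e)\leq(1+C\theta^2)\mathbf{E}-c(\mathbf{g}+\mathbf{h}).\]
Let $\mathbf{E}''$ be the contribution of the good tiles to $\mathbf{E}'$. We may assume $C_1\geq1$. By Proposition \ref{proplocal} and the triangle inequality,
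\[\mathbf{E}''\leq CC_1(\mathbf{g}+\mathbf{h}+\mathbf{E}/\log r).\]
We have $W_{k-1}=e^{-\theta}W$ on bad tiles and $W_{k-1}\leq W$ on good ones. Therefore
\begin{align*}
\mathbf{E}_{k-1}(\bu')&\leq e^{-\theta}\mathbf{E}'+\theta\mathbf{E}''\\
&\leq\left(e^{-\theta}(1+C\theta^2)+\frac{CC_1\theta}{\log r}\right)\mathbf{E}-\left(ce^{-\theta}-CC_1\theta\right)(\mathbf{g}+\mathbf{h}).
\end{align*}
Choose $\theta$ small and then $k_1$ large.
\end{proof}

\section{Proofs of Theorem \ref{thmmain} and Corollary \ref{cormain}}\label{secproof}
Put $\Delta:=1/2-p$. Since $\mu\leq2\sigma$, we may assume that $\Delta$ is small. We start the iteration from a potential whose energy is not concentrated on rare events.

\begin{lemma}\label{lemstart}
There is a random complex $\phi\in\F$ such that $\phi(x)-x$ is stationary and square integrable, and $E_p|\nabla\phi(e)|^2\leq C\sigma(p)$ for each edge $e$. Moreover, if the event $F$ depends only on sites within distance $\Delta^{-2}$ of $e$, then
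\begin{equation}\label{eqrare}
E_p\left[|\nabla\phi(e)|^2\mathbf{1}_F\right]\leq C\left(\Delta^{-24}P_p(F)+e^{-c/\sqrt{\Delta}}\right)\sigma(p).
\end{equation}
\end{lemma}
\begin{proof}
Give conductance $\mathbf{a}(e)=\Delta^{-8}$ to edges between black sites, and $\mathbf{a}(e)=1$ to the others. For $\gamma>0$, let $\chi$ be the bounded solution of
\[\gamma\chi+\nabla^*(\mathbf{a}\nabla\psi)=0,\qquad\psi(x):=x+\chi(x).\]
It is defined for every coloring. Among stationary square integrable $\chi$, it minimizes
\[E_p\Big[\gamma|\chi(0)|^2+\tfrac12\sum_{e\ni0}\mathbf{a}(e)|\nabla\psi(e)|^2\Big].\]
Take nearly optimal potentials in the definition of $\sigma(p)$, one for each coordinate direction, and average them over each hexagon. By the Poincar\'e inequality this gives an element of $\F$ with energy at most $C\sigma(p)$ per site. Its gradient is stationary and has the same mean as that of $x\mapsto x$. Such a gradient is an $L^2$ limit of gradients of $x+\chi(x)$ with $\chi$ stationary and square integrable \cite{JKO94}. So we can fix $\gamma$ so small that
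\begin{equation}\label{eqpsi}
E_p[\mathbf{a}(e)|\nabla\psi(e)|^2]\leq C\sigma(p).
\end{equation}

Suppose that two colorings differ only in $B(n)$, and let primes refer to the second. Then $\chi'-\chi\in\ell^2$ solves
\[(\gamma+\nabla^*\mathbf{a}'\nabla)(\chi'-\chi)=\nabla^*((\mathbf{a}-\mathbf{a}')\nabla\psi).\]
Testing with $\chi'-\chi$ gives $\D(\psi';B(n+1))\leq4\Delta^{-16}\D(\psi;B(n+1))$. Apply this to a coloring and its independent resampling in $B(n)$. For each event $F$ determined by $B(n)$, we get
\begin{equation}\label{eqresample}
E_p[\D(\psi;B(n+1))\mathbf{1}_F]\leq C\Delta^{-16}n^2P_p(F)\sigma(p).
\end{equation}

Let $\mathcal{C}(x)$ be the black cluster of $x$, with $\mathcal{C}(x)=\{x\}$ for white $x$. Let $\phi(x)$ be the average of $\psi$ over $\mathcal{C}(x)$. Then $\phi\in\F$, and
\begin{equation}\label{eqavg}
|\phi(x)-\psi(x)|^2\leq|\mathcal{C}(x)|\,\D(\psi;\mathcal{C}(x)).
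\end{equation}
The event that $\mathcal{C}(0)$ has radius $n$ is determined by $B(n+1)$. By \eqref{eqexp} and \eqref{eqresample}, the radii $n>\Delta^{-2}$ contribute at most $Ce^{-c/\sqrt\Delta}\sigma(p)$ to the expectation of \eqref{eqavg}. The other clusters satisfy $|\mathcal{C}|^2\leq C\Delta^{-8}$. So the sum of \eqref{eqavg} over the sites of such a cluster is at most $C\sum_{e\in\mathcal{C}}\mathbf{a}(e)|\nabla\psi(e)|^2$. By stationarity and \eqref{eqpsi}, $E_p|\phi(0)-\psi(0)|^2\leq C\sigma(p)$, and the first claims follow.

For \eqref{eqrare}, let $0\in e$. If the clusters of both endpoints have radius at most $\Delta^{-2}$, then $|\nabla\phi(e)|^2\leq C\Delta^{-4}\D(\psi;B(2\Delta^{-2}))$, and we apply \eqref{eqresample}. Larger radii are treated as above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Choose $K$ with $4^K\leq\Delta^{-1}<4^{K+1}$. Fix an absolute constant $t$ with $e^{t}\geq4^{26}C_2$. Take the parameters given by Proposition \ref{propbad} for this $t$, and then $\theta$ and $k_1$ from Proposition \ref{propstep}. Increasing $k_0$, we may assume $k_0\geq k_1$.

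Let $\Xi$ be a symmetric matrix of norm one. Let $\bu^K$ be the motion with $a=\Xi\phi$ and $\omega=0$. Put $\bu^{k-1}:=\mathsf{R}_k\bu^k$ for $k=K,\dots,k_0$, and $\bu:=\bu^{k_0-1}$. By Lemma \ref{lemstart} and Proposition \ref{propstep},
\[\mathbf{E}_{k_0-1}(\bu)\leq Ce^{-\theta K/2}\sigma(p).\]
Let $F_e$ be the event in Proposition \ref{propbad}. Off $F_e$ we have $W_{k_0-1}(z_e)\geq e^{-\theta K/4}$. On $F_e$ we use \eqref{eqcrude}, which gives $\En_1(\bu;e)\leq C_2^K\D(\phi;B(x,9\cdot2^K))$ for an endpoint $x$ of $e$. So \eqref{eqrare} and the choice of $t$ yield
\[E_p[\En_1(\bu;e)\mathbf{1}_{F_e}]\leq C\,(4C_2)^K\left(\Delta^{-24}e^{-tK}+e^{-c/\sqrt\Delta}\right)\sigma(p)\leq C\Delta\,\sigma(p).\]
Altogether, with $\epsilon:=\theta/(4\log4)$,
\begin{equation}\label{eqfinal}
\sum\nolimits^*_e\En_1(\bu;e)\leq C\left(e^{-\theta K/4}+\Delta\right)\sigma(p)\leq C\Delta^{\epsilon}\sigma(p).
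\end{equation}
The fields $u_x(x)-\Xi x$ and $\omega(x)$ commute with translations by $2^K\V$. They are square integrable, because each correction $\mathsf{P}_z\bu^k$ has bounded support and integrable energy.

It remains to pass to the plane. For black $x$, let $\tilde\chi_x(w):=(1/10-\mathrm{dist}(w,H_x))_+$, with the Euclidean distance. For white $x$, multiply the same expression by the minimum of $1$ and the distance from $w$ to the black hexagons. The sum of these functions is bounded below, so normalizing them gives a uniformly Lipschitz partition of unity $(\chi_x)$. Put
\[u(w):=\sum_x\chi_x(w)u_x(w).\]
On a black hexagon only sites of its own cluster contribute, so $u$ is a rigid motion there. On any hexagon $H_y$ we have $u-u_y=\sum_{x\sim y}\chi_x(u_x-u_y)$. Hence
\[|\nabla^{sym}u|^2\leq C\sum_{e\ni y}\En_1(\bu;e)\quad\text{on }H_y.\]
The field $u(w)-\Xi w$ commutes with translations by $2^K\V$, and it is square integrable together with its gradient. Averaging the construction over the $4^K$ translates of the grids gives a stationary field, and so an admissible displacement with mean gradient $\Xi$. By convexity and \eqref{eqfinal}, its energy is at most $C\Delta^\epsilon\sigma(p)$.
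\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]
By Jensen's inequality, $\mu(p)\geq1$ and $\sigma(p)\geq1$. Give each site the first coordinate of the center of mass of $\mathcal{C}(x)$, and interpolate with $(\chi_x)$. This potential and \eqref{eqexp} show that $\sigma(p)\leq C(1+E_p[\mathrm{diam}(\mathcal{C}(0))^2])\leq C\Delta^{-3}$. So the four exponents are finite. The two inequalities follow by taking logarithms in Theorem \ref{thmmain}.
\end{proof}

\end{document}
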